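\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}[2]{\mathrm{D}(#1\,\|\,#2)}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}

\title{Entropy trickles down}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oppenheim's trickling-down theorem deduces a spectral gap for a simplicial complex from spectral gaps of its smallest links. We prove trickling-down theorems for relative entropy. Suppose that the facets of a connected complex have $k$ vertices, and that each link of codimension two contracts entropy by a factor $\frac{1+\lambda}{2}$, where $\lambda<\frac{1}{2k-1}$. Then the down-up walk contracts entropy by a factor $1-\delta/k$, where $\delta=1-\frac{2(k-1)\lambda}{1-\lambda}$. We assume nothing about marginals, external fields or larger links. When the links are hypercontractive the constants become sharp: $\lambda$ trickles down to $\frac{\lambda}{1-\lambda}$, and a system of random variables satisfies the entropy factorization and subadditivity inequalities of the Gaussian with the same pairwise conditional correlations.

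One consequence is that a $2$-dimensional expander whose links are hypercontractive with $\lambda<\frac12$ must have polynomial degree. This obstructs an approach to sparser expanders proposed by Liu, Mohanty, Schramm and Yang.

The method also applies to quantum relative entropy. For every translation-invariant, finite-range commuting Hamiltonian on $\mathbb Z^d$, we prove that the Davies dynamics at high temperature satisfies a modified log-Sobolev inequality with a constant independent of the volume.
\end{abstract}

\section{Introduction}

The expansion of a simplicial complex can be checked locally. If a $2$-dimensional complex is connected and every vertex link has second eigenvalue at most $\lambda<\frac12$, then its $1$-skeleton has second eigenvalue at most $\frac{\lambda}{1-\lambda}$. This is the trickling-down theorem of Oppenheim \cite{Opp18}. When facets have $k$ vertices, iterating it controls the whole complex from links of codimension two with $\lambda<\frac1{k-1}$. The theorem underlies both constructions of high-dimensional expanders \cite{KO18} and the analysis of Markov chains \cite{ALOV19,AL20}.

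A spectral gap is a statement about variance. It bounds mixing times only up to a factor $\log(1/\pi_{\min})$, and it does not show that small sets expand better than large ones. Relative entropy does both, and there is now a substantial theory of entropy on complexes \cite{CGM21,GM20,CLV21,AJKPV22,CE22}. Its general criteria start from more than Oppenheim's hypothesis. They need information about links of all dimensions, or bounded marginals, or expansion under every external field.

Entropy also bears on how sparse an expander can be. Liu, Mohanty, Schramm and Yang \cite{LMSY23} showed that random points on a sphere span $2$-dimensional expanders of degree $n^{\varepsilon}$, and that the bound $\frac{\lambda}{1-\lambda}$ is attained there. They asked whether sampling from some other space gives subpolynomial degree. A graph of subpolynomial degree cannot contract entropy by a constant factor. So a space is useless for this purpose if its links force global entropy contraction. Both subjects lead to the same question.
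\begin{center}
\emph{Does entropy contraction in the smallest links imply entropy contraction in the whole complex?}
\end{center}
We show that it does.

\subsection{Our results}

Classical state spaces are finite unless we say otherwise, and $\KL{\nu}{\pi}$ is the relative entropy.

\begin{definition}[Complex]
A \emph{complex of rank $k$} is a distribution $\pi$ on $k$-element sets, called facets. If $\nu$ is a distribution on the facets, $\nu_j$ is the law of a uniformly random $j$-subset of a facet drawn from $\nu$, and $F_j(\nu)=\KL{\nu_j}{\pi_j}$. The \emph{link} of a set $S$ is the law of $T\setminus S$ for $T\sim\pi$ conditioned on $T\supseteq S$. The links of rank $2$, which are weighted graphs, are the \emph{top links}. The \emph{$1$-skeleton} is $\pi_2$. The \emph{down-up walk} deletes a uniformly random vertex of the current facet and resamples it from $\pi$ given the others.
\end{definition}

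\begin{definition}[Entropic expander]
Let $0\le\lambda<1$. A weighted graph is \emph{$\lambda$-entropic} if $F_1(\nu)\le\frac{1+\lambda}{2}F_2(\nu)$ for every distribution $\nu$ on its edges.
\end{definition}

For $\nu$ infinitesimally close to $\pi$, this says that the second eigenvalue is at most $\lambda$. It is a one-sided condition, so it allows bipartite links. Our first result is the entropic form of Oppenheim's theorem for $2$-dimensional complexes.

\begin{theorem}\label{thm:2d}
Suppose a complex of rank $3$ has a connected $1$-skeleton and $\lambda$-entropic vertex links, with $\lambda<\frac13$. Then its $1$-skeleton is $\frac{2\lambda}{1-\lambda}$-entropic.
\end{theorem}

In higher dimensions we also treat partite complexes, that is, random vectors $X=(X_1,\dots,X_k)$ with law $\pi$. For $\nu\ll\pi$ and $S\subseteq[k]$, let $F(S)$ be the relative entropy of the marginals of $X_S$ under $\nu$ and $\pi$. Put
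\[
D_i=F([k])-F([k]\setminus i),
\]
the entropy lost by resampling $X_i$. A pair $(X_1,X_2)$ is \emph{$\lambda$-entropic} if $F(1)+F(2)\le(1+\lambda)F(12)$ for all $\nu$.

\begin{theorem}[Trickling down for entropy]\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose a complex of rank $k$ has an irreducible down-up walk and $\lambda$-entropic top links. If $\delta=1-\frac{2(k-1)\lambda}{1-\lambda}>0$, then for every $\nu$,
\[
F_{k-1}(\nu)\le\Bigl(1-\frac\delta k\Bigr)F_k(\nu).
\]
\item[(b)] Suppose the Glauber dynamics of $X$ is irreducible, and each pair $(X_i,X_j)$ is $\lambda_{ij}$-entropic given any value of all the other variables. If $\delta=1-\max_i\sum_{j\ne i}\frac{2\lambda_{ij}}{1-\lambda_{ij}}>0$, then $\delta\,F([k])\le\sum_iD_i$ for every $\nu$.
\end{enumerate}
In both cases the walk is within total variation distance $\varepsilon$ of $\pi$ after $\frac k\delta\log\frac{\log(1/\pi_{\min})}{2\varepsilon^2}$ steps.
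\end{theorem}

The top links of a matroid are $0$-entropic. So the case $\lambda=0$ is the optimal entropy contraction for matroids of Cryan, Guo and Mousa \cite{CGM21}, which receives a half-page proof. Section~\ref{sec:example} gives an example with exponentially small marginals where Dobrushin's condition fails and Theorem~\ref{thm:main} applies.

These two theorems lose a factor of about $2$ in $\lambda$ compared with the spectral theory. The loss disappears when the links satisfy Nelson's inequality \cite{Nel73}, which holds for a pair of Gaussians with correlation $c$.

\begin{definition}[Hypercontractive pair]
Let $0\le c\le1$. A pair $(X,Y)$ is \emph{$c$-hypercontractive} if
\[
\E[g(X)h(Y)]\le\|g\|_{1+ct}\,\|h\|_{1+c/t}\qquad\text{for all }g,h\ge0\text{ and }t>0 .
\]
A graph is $c$-hypercontractive if the endpoints of a random oriented edge are.
\end{definition}

Call $X$ \emph{totally connected} if the support of each pair $(X_i,X_j)$, given any value of any subset of the other variables, is a connected bipartite graph.

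\begin{theorem}[Sharp trickling down]\label{thm:sharp}
Let $X$ be totally connected, and suppose each pair $(X_i,X_j)$ is $c_{ij}$-hypercontractive given any value of all the other variables. Let $C=(c_{ij})$, with zero diagonal, and suppose $\|C\|<1$. Let $R$ be the correlation matrix of the Gaussian with covariance $(I-C)^{-1}$. Then:
\begin{enumerate}
\item[(a)] Each pair $(X_i,X_j)$ is $R_{ij}$-hypercontractive.
\item[(b)] For every $\nu$, with $a_i=\sqrt{D_i}$, we have $F([k])\le a^{\top}(I-C)^{-1}a\le\frac{1}{1-\|C\|}\sum_iD_i$.
\item[(c)] For every $\nu$, we have $\sum_iF(i)\le\|R\|\,F([k])\le\frac1{1-\|C\|}F([k])$.
\end{enumerate}
\end{theorem}

Part (b) is approximate tensorization of entropy, and part (c) is entropic independence. The Gaussian attains the bounds in all three parts (Section~\ref{sec:tight}). In dimension two we recover Oppenheim's constant exactly.

\begin{corollary}\label{cor:2d}
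Suppose a complex of rank $3$ has a connected $1$-skeleton and $\lambda$-hypercontractive vertex links, with $\lambda<\frac12$. Then its $1$-skeleton is $\frac\lambda{1-\lambda}$-hypercontractive.
\end{corollary}

\begin{corollary}[Degree lower bound]\label{cor:degree}
Set $\kappa=\frac{1-3\lambda}{1+\lambda}$ under the hypotheses of Theorem~\ref{thm:2d}, and $\kappa=1-2\lambda$ under those of Corollary~\ref{cor:2d}.
\begin{enumerate}
\item[(a)] If $\pi_1$ is uniform on $N$ vertices, then some vertex has at least $(N/2)^{\kappa}$ neighbors.
\item[(b)] Suppose $\pi$ is uniform on the triangles of an $N$-vertex graph in which each vertex has $pN$ neighbors and each edge lies in $p'pN$ triangles. Restrict to $n$ random vertices. If $npp'\ge1$, then $np\ge n^{\kappa/(1+\kappa)}$.
\end{enumerate}
\end{corollary}

In (b), $np$ is essentially the average degree of the restriction, and when $npp'\ll1$ most of its edges lie in no triangle. So the question of \cite{LMSY23} has a negative answer for all such base complexes. By (a), expanders of subpolynomial degree, such as those of \cite{LSV05,KO18,Gol23,HR26}, must have links that expand much worse in entropy than their eigenvalues may suggest. In particular, spectral hypotheses alone cannot give our conclusions.

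\subsection{Commuting quantum Hamiltonians}

The proof of Theorem~\ref{thm:main} uses little beyond the chain rule and data processing, and the idea carries over to quantum states. Fix a translation-invariant, finite-range interaction $(h_Z)$ on $\mathbb Z^d$ whose terms commute, with a copy of $\mathbb C^b$ at each site. For finite $\Lambda\subset\mathbb Z^d$, let $H=\sum_{Z\subseteq\Lambda}h_Z$ and $\sigma=e^{-\beta H}/\tr e^{-\beta H}$. The Davies generator $\cL=\sum_{j\in\Lambda}\cL_j$ is the standard model of this system coupled to a heat bath. We define it in Section~\ref{sec:quantum}. Let $E_j=\lim_{t\to\infty}e^{t\cL_j}$.

\begin{theorem}\label{thm:quantum}
For every such interaction there are $\beta_0>0$ and $K<\infty$ such that, for all $0<\beta\le\beta_0$, all finite $\Lambda$ and all states $\rho$,
\[
\KL{\rho}{\sigma}\le K\sum_{j\in\Lambda}\KL{\rho}{E_j\rho}.
\]
Consequently $\KL{e^{t\cL}\rho}{\sigma}\le e^{-\alpha t}\KL{\rho}{\sigma}$, with $\alpha>0$ independent of $\Lambda$.
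\end{theorem}

The threshold $\beta_0$ depends on the interaction terms themselves, and not only on their norms and range.

\subsection{Related work}

\noindent\textbf{Spectral trickling down.}
Oppenheim's theorem comes from Garland's method. The Hilbert space counterpart of Theorem~\ref{thm:sharp}(b) is Kassabov's inequality for subspace arrangements \cite{Kas11}. We borrow his induction by Schur complements and his use of spherical triangles. Leake and Oveis Gharan \cite{LO25} derive spectral independence from a matrix of pairwise spectral influences.

\medskip\noindent\textbf{Entropy on complexes.}
Guo and Mousa \cite{GM20} and Chen, Liu and Vigoda \cite{CLV21} combine entropy contraction in links of \emph{all} dimensions. The local input comes from spectral independence, together with bounded marginals \cite{CLV21} or control of all external fields \cite{AJKPV22,CE22}. Other routes use contraction in a Wasserstein metric, which covers Dobrushin's condition \cite{CMS25,CS24}, or Hessian bounds in Euclidean space \cite{Mar13}. To our knowledge, no earlier theorem starts from entropy contraction in the top links alone. Comparing the decay of two functionals along a semigroup goes back to Bakry and \'Emery \cite{BE85}, and Caputo, Dai Pra and Posta \cite{CDP09} developed it for discrete chains.

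\medskip\noindent\textbf{Quantum Gibbs samplers.}
Kastoryano and Brand\~ao \cite{KB16} proved a uniform spectral gap for commuting Hamiltonians at high temperature. Modified log-Sobolev inequalities independent of the volume are known for $2$-local commuting Hamiltonians and for chains \cite{CRS20,KACR25}, and for special families such as CSS codes \cite{SCG25}. To our knowledge the general commuting case was open. We rely on the comparison between relative entropy and a quadratic form due to Gao and Rouz\'e \cite{GR22}.

\subsection{Discussion and open questions}

\paragraph{The factor of two.} We do not know whether Theorem~\ref{thm:2d} holds for all $\lambda<\frac12$, or Theorem~\ref{thm:main}(a) for all $\lambda<\frac1{k-1}$. We also do not know whether the hypothesis of Theorem~\ref{thm:main} implies entropic independence.

\paragraph{Lower temperatures.} The proof of Theorem~\ref{thm:quantum} needs an approximate subadditivity inequality at a single scale. Does a uniform spectral gap already imply this inequality? Non-commuting Hamiltonians are beyond our argument.

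\subsection{Overview of the proof}

Spectral proofs use the triangle inequality in $L^2$, which relative entropy lacks. We replace it in two ways.

\paragraph{Tracking what remains to be resampled.} Let $D_{ij}$ be the entropy lost by resampling $X_i$ and $X_j$ together. Resampling $X_j$ sets $D_j$ to zero. By the chain rule, it raises $D_i$ to at most $D_{ij}-D_j$. This quantity lives in a top link, where the hypothesis says that it is barely larger than $D_i$. So $\sum_iD_i$ decreases along the dynamics at least $\delta$ times as fast as the entropy does. Both tend to zero, so the first is at least $\delta$ times the second. The quantum proof uses the same comparison with boxes in place of sites.

\paragraph{Self-improvement.} Hypercontractivity can be read as a lower bound on a sum of two angles. For three variables, we encode a distribution $\nu$ as a configuration of points on the $2$-sphere. The triangle inequality there bounds each unconditional hypercontractivity constant in terms of the other two. Connectivity makes these constants less than $1$, and a continuity argument then pushes them down to their Gaussian values.

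\subsection*{Organization}
Section~\ref{sec:prelim} has preliminaries. Sections~\ref{sec:2d}, \ref{sec:main}, \ref{sec:sharp} and \ref{sec:quantum} prove Theorems~\ref{thm:2d}, \ref{thm:main}, \ref{thm:sharp} and \ref{thm:quantum} respectively. Section~\ref{sec:tight} discusses tightness and proves Corollary~\ref{cor:degree}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Expectations and norms are taken under $\pi$. We write $F(T\mid S)=F(S\cup T)-F(S)$. By the chain rule, this is the $\nu$-average of the relative entropy between the conditional laws of $X_T$ given $X_S$. So a linear inequality that holds given each value of $X_S$ also holds for $F(\cdot\mid S)$.

For a density $f=d\nu/d\pi$, let $\Ent f=\E[f\log f]$ and $E_Sf=\E[f\mid X_{[k]\setminus S}]$, and put
\[
D_S(f)=\Ent f-\Ent E_Sf=\E[f\log(f/E_Sf)]=F(S\mid[k]\setminus S).
\]
This is increasing in $S$, and $D_T(E_Sf)=D_T(f)-D_S(f)$ for $S\subseteq T$.

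The following duality is standard \cite{CC09}.

\begin{fact}\label{fact:dual}
Let $p,q\ge1$. The inequality $\frac{F(1)}p+\frac{F(2)}q\le F(12)$ holds for all $\nu$ if and only if $\E[g(X_1)h(X_2)]\le\|g\|_p\|h\|_q$ for all $g,h\ge0$. A graph is $\lambda$-entropic if and only if $\E[g(x)g(y)]\le\|g\|_{1+\lambda}^2$ for all $g\ge0$, where $xy$ is a random edge.
\end{fact}
\begin{proof}
We use the variational formula $\log\E e^{\phi}=\max_\nu\{\E_\nu\phi-\KL\nu\pi\}$. Given $\nu$, apply it to $\phi=\log(gh)$, where $g^p$ and $h^q$ are the marginal densities of $\nu$. This proves ``if''. Given $g$ and $h$, take $\nu\propto gh\,\pi$. Then $\log\E[gh]=\E_\nu\log g+\E_\nu\log h-F(12)$, while $\E_\nu\log g\le\frac{F(1)}p+\log\|g\|_p$, and similarly for $h$. This proves ``only if''. For graphs, restrict to $g=h$ and symmetric $\nu$.
\end{proof}

\begin{lemma}\label{lem:forms}
The following are equivalent.
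\begin{enumerate}
\item[(i)] $(X_1,X_2)$ is $c$-hypercontractive.
\item[(ii)] $(1-c^2)F(12)\le D_1+D_2+2c\sqrt{D_1D_2}$ for all $\nu$.
\item[(iii)] $\arccos\sqrt{F(1)/F(12)}+\arccos\sqrt{F(2)/F(12)}\ge\arccos c$ for all $\nu\ne\pi$.
\end{enumerate}
If (i) holds given each value of some other variables $X_S$, then (ii) and (iii) hold for $F(\cdot\mid S)$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:dual}, (i) says that $\frac{F(1)}{1+ct}+\frac{F(2)}{1+c/t}\le F(12)$ for all $t>0$. These inequalities are linear, which gives the last sentence. Substituting $F(1)=F(12)-D_2$ and $F(2)=F(12)-D_1$ turns them into $(1-c^2)F(12)\le(1+ct)D_1+(1+c/t)D_2$. Optimizing over $t$ gives (ii).

Let $\varphi,\varphi'$ be the two angles in (iii), and let $\theta=\arccos c$. Then (ii) reads
\[
\sin^2\theta\le\sin^2\varphi+\sin^2\varphi'+2\cos\theta\sin\varphi\sin\varphi'.
\]
The right side is strictly increasing in each of $\varphi,\varphi'\in[0,\frac\pi2]$. It equals the left side when $\varphi+\varphi'=\theta$. So (ii) and (iii) are equivalent.
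\end{proof}

\begin{lemma}\label{lem:apriori}
If the support of $(X_1,X_2)$ is a finite connected bipartite graph, then the pair is $c$-hypercontractive for some $c<1$.
\end{lemma}
\begin{proof}
On a finite probability space, $\Var\sqrt f\le\Ent f\le K_1\Var\sqrt f$, where $K_1$ depends only on the space \cite{DS96}. By connectivity, $\Var g\le K_2(\E\Var(g\mid X_1)+\E\Var(g\mid X_2))$ for some $K_2$. Hence $F(12)\le K_1K_2(D_1+D_2)$, and Lemma~\ref{lem:forms}(ii) holds for $c$ close to $1$.
\end{proof}

\section{Trickling down in dimension two}\label{sec:2d}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
We may assume $\lambda>0$, since the case $\lambda=0$ follows by taking a limit. Let $P$ be the random walk on the $1$-skeleton, and let $p=1+\frac{2\lambda}{1-\lambda}$. Choose $g\ge0$ to maximize $\E[g(y)g(z)]$ over random edges $yz$, subject to $\|g\|_p=1$. Call the maximum $M$. By Fact~\ref{fact:dual}, it suffices to show that $M=1$.

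The first-order condition for the maximum is $Pg=Mg^{p-1}$. This also holds where $g$ vanishes, because $p>1$.

A random edge is a random edge of the link of a random vertex $x$, and the vertex distribution of that link is $P(x,\cdot)$. Since $\frac2{1+\lambda}=1+\frac1p$, we have $\|g\|_{1+\lambda}^2\le\|g\|_1\|g\|_p$ on any probability space. Applying the hypothesis in each link, then the first-order condition, and then H\"older's inequality,
\[
M\le\E\bigl[Pg\cdot(Pg^p)^{1/p}\bigr]=M\,\E\bigl[(g^p)^{1-1/p}(Pg^p)^{1/p}\bigr]\le M .
\]
So H\"older's inequality is an equality. Both $g^p$ and $Pg^p$ have mean $1$, and therefore $Pg^p=g^p$. By connectivity $g$ is constant, and $M=1$.
\end{proof}

\section{Trickling down in all dimensions}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (b). By continuity we may assume that the density of $\nu$ is positive. Evolve it by $\partial_tf=\sum_j(E_jf-f)$. Let
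\[
\cE_i=\E\bigl[(f-E_if)\log(f/E_if)\bigr]=D_i+\E\bigl[E_if\log(E_if/f)\bigr]\ \ge\ D_i .
\]
Differentiating gives
\begin{equation}\label{eq:derivs}
\partial_t\Ent f=-\sum_i\cE_i,\qquad
\partial_tD_i=-\cE_i+\sum_{j\ne i}\Bigl(\E\bigl[E_jf\log(f/E_if)\bigr]-D_i\Bigr).
\end{equation}

For any positive density $g$, the function $\tilde g=f\cdot E_ig/E_if$ is also a density. Hence $D_i(g)-\E[g\log(f/E_if)]=\E[g\log(g/\tilde g)]\ge0$. Taking $g=E_jf$,
\begin{equation}\label{eq:key}
\E\bigl[E_jf\log(f/E_if)\bigr]\le D_i(E_jf)\le D_{ij}(E_jf)=D_{ij}(f)-D_j(f).
\end{equation}
The hypothesis on the pair $(X_i,X_j)$, averaged over the other variables, says
\begin{equation}\label{eq:local}
(D_{ij}-D_i)+(D_{ij}-D_j)\le(1+\lambda_{ij})D_{ij}.
\end{equation}
Equivalently, $D_{ij}-D_i-D_j\le\frac{\lambda_{ij}}{1-\lambda_{ij}}(D_i+D_j)$. Combining this with \eqref{eq:derivs} and \eqref{eq:key},
\[
\partial_t\sum_iD_i\le-\sum_i\cE_i+(1-\delta)\sum_iD_i\le-\delta\sum_i\cE_i=\delta\,\partial_t\Ent f .
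\]
So $\sum_iD_i-\delta\Ent f$ is non-increasing. By irreducibility $f\to1$, so this quantity tends to $0$. It is therefore nonnegative at time $0$, which proves (b).

For (a), let $X$ be a uniformly random ordering of a facet, and view $f$ as a symmetric function of $X$. On symmetric functions the flow is the down-up walk in continuous time, so $f$ stays symmetric and tends to $1$. The hypothesis was used only in \eqref{eq:local}, for the symmetric function $f$ itself. There it says exactly that the top links are $\lambda$-entropic. Thus $\delta F_k\le\sum_iD_i=k(F_k-F_{k-1})$.

Finally, convexity gives $\Ent(\frac1k\sum_iE_if)\le\Ent f-\frac1k\sum_iD_i\le(1-\frac\delta k)\Ent f$. The mixing bound follows from Pinsker's inequality.
\end{proof}

\subsection{Verifying the hypothesis}\label{sec:example}

A pair can be $\lambda$-entropic for small $\lambda$ while being far from independent in total variation.

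\begin{lemma}\label{lem:interp}
Suppose $(X_1,X_2)$ has maximal correlation at most $\rho$, and density at most $B\ge2$ with respect to the product of its marginals. If $0<\lambda<1$ and $B\rho^{2\lambda}\le\lambda^2$, then the pair is $\lambda$-entropic.
\end{lemma}
\begin{proof}
The bilinear form $\operatorname{Cov}(g(X_1),h(X_2))$ has norm at most $B$ on $L^1\times L^1$, and at most $\rho$ on $L^2\times L^2$. Let $p=1+\lambda$. By the Riesz--Thorin theorem, its norm on $L^p\times L^p$ is at most $(B^{1-\lambda}\rho^{2\lambda})^{1/p}\le\lambda$. So
\[
\E[gh]\le\E g\,\E h+\lambda\|g-\E g\|_p\|h-\E h\|_p .
\]
The Ricard--Xu inequality \cite{RX16} states that $(\E g)^2+(p-1)\|g-\E g\|_p^2\le\|g\|_p^2$ for $1<p\le2$. By Cauchy--Schwarz, $\E[gh]\le\|g\|_p\|h\|_p$. Now apply Fact~\ref{fact:dual}.
\end{proof}

For example, take a graph on $k$ vertices with maximum degree $\Delta\ge2$. Let $\pi$ be uniform on assignments of vectors in $\mathbb F_q^m$ to the vertices such that adjacent vectors are orthogonal. The Glauber dynamics is irreducible, since each vector can be set to zero. One neighbor can move a conditional law by $1-\frac1q$ in total variation, so Dobrushin's condition fails. The marginals are exponentially small in $m$.

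Given all the other vectors, non-adjacent vectors are independent. An adjacent pair is uniform on the zeros of a bilinear form of rank $r\ge m-2\Delta$. The indicator of this zero set is $\frac1q$ plus an average of additive characters of the form, with operator norm at most $q^{-r/2}$. Each row and column has density at least $\frac1q$. So Lemma~\ref{lem:interp} applies with $\rho=q^{1-r/2}$ and $B=2q$. It gives $\lambda=\frac1{4\Delta+1}$ once $m$ exceeds a large constant times $\Delta(1+\log_q\Delta)$. Theorem~\ref{thm:main}(b) then gives $\delta=\frac12$ and mixing time $O(k\log(km\log q))$.

\section{Sharp trickling down for hypercontractivity}\label{sec:sharp}

\subsection{Three variables}

\begin{lemma}\label{lem:three}
Theorem~\ref{thm:sharp}(a) holds for $k=3$.
\end{lemma}

Let $\rho_{ij}$ be the least $c$ for which the unconditioned pair $(X_i,X_j)$ is $c$-hypercontractive. By Lemma~\ref{lem:apriori}, $\rho_{ij}<1$. For $r,s\in[0,1]$, define
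\[
G_c(r,s)=rs+c\sqrt{(1-r^2)(1-s^2)} .
\]

\begin{claim}\label{claim:improve}
We have $\rho_{12}\le\max\{G_{c_{12}}(r,s):0\le r\le\rho_{13},\ 0\le s\le\rho_{23}\}$. The same holds after permuting the indices.
\end{claim}
\begin{proof}
Take any law of $(X_1,X_2)$ other than $\pi_{12}$. Extend it to $\nu$ by drawing $X_3$ from $\pi$ given $(X_1,X_2)$, so that $F(123)=F(12)$. The inequalities below are homogeneous, so we rescale $F$ to have $F(12)=1$. For $i=1,2$, define angles in $[0,\frac\pi2]$ by
\[
\cos^2\varphi_i=\frac{F(i\mid3)}{F(12\mid3)},\qquad
\cos^2\psi_i=\frac{F(3)}{F(i3)},\qquad
\cos^2\chi_i=\frac{F(i)}{F(i3)} .
\]
An angle is $\frac\pi2$ if its denominator vanishes. Lemma~\ref{lem:forms}(iii) gives
\[
\varphi_1+\varphi_2\ge\arccos c_{12},\qquad\psi_i+\chi_i\ge\arccos\rho_{i3}.
\]

Let $w\in\mathbb R^3$ be the unit vector at longitude $0$ with height $\sqrt{F(3)}$. Its horizontal part has length $\sqrt{F(12\mid3)}$. Let $\Pi_1$ and $\Pi_2$ be the vertical half-planes at longitudes $\varphi_1$ and $-\varphi_2$. The projection of $w$ to $\Pi_i$ has height $\sqrt{F(3)}$ and horizontal part $\sqrt{F(i\mid3)}$. So it has length $\sqrt{F(i3)}$ and makes the angle $\psi_i$ with the north pole.

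Let $x_i\in\Pi_i$ be the unit vector at angle $\theta_i=\min(\psi_i+\chi_i,\frac\pi2)$ from the north pole. Then $0\le\cos\theta_i\le\rho_{i3}$. Since $0\le\theta_i-\psi_i\le\chi_i$,
\[
\langle w,x_i\rangle=\sqrt{F(i3)}\cos(\theta_i-\psi_i)\ge\sqrt{F(i)} .
\]
The triangle inequality on the sphere now gives
\[
\arccos\sqrt{F(1)}+\arccos\sqrt{F(2)}\ge\arccos\langle x_1,x_2\rangle .
\]
Moreover,
\[
\langle x_1,x_2\rangle=\cos\theta_1\cos\theta_2+\sin\theta_1\sin\theta_2\cos(\varphi_1+\varphi_2)\le G_{c_{12}}(\cos\theta_1,\cos\theta_2).
\]
The claim follows from Lemma~\ref{lem:forms}(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
By continuity we may assume that every $c_{ij}$ is positive. For $1\le t<1/\|C\|$, let $R(t)$ be the correlation matrix of the Gaussian with covariance $(I-tC)^{-1}$. Its off-diagonal entries lie in $(0,1)$. As $t\uparrow1/\|C\|$ they tend to $1$, because the top eigenvector of $C$ is simple and positive. Since each $\rho_{ij}<1$, there is a least $t$ such that $\rho_{ij}\le R_{ij}(t)$ for all three pairs. We must show that $t=1$.

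Suppose $t>1$. Write $r_0=R_{13}(t)$, $s_0=R_{23}(t)$ and $u_0=R_{12}(t)$. The partial correlations of this Gaussian are the numbers $tc_{ij}\in(0,1)$. Therefore
\[
u_0=G_{tc_{12}}(r_0,s_0),\qquad s_0\ge r_0u_0,\qquad r_0\ge s_0u_0 .
\]
The function $G_{tc_{12}}$ is concave in $(r^2,s^2)$. Its partial derivatives in $r$ and $s$ at $(r_0,s_0)$ are
\[
\frac{s_0-r_0u_0}{1-r_0^2}\ge0\qquad\text{and}\qquad\frac{r_0-s_0u_0}{1-s_0^2}\ge0 .
\]
So its maximum on $[0,r_0]\times[0,s_0]$ is $u_0$. On this compact box, $G_{c_{12}}<G_{tc_{12}}$. Claim~\ref{claim:improve} now gives $\rho_{12}<R_{12}(t)$, and likewise for the other two pairs. This contradicts the minimality of $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2d}]
Apply Lemma~\ref{lem:three} to a randomly ordered triangle, with every $c_{ij}=\lambda$. Then $\|C\|=2\lambda$ and $R_{ij}=\frac\lambda{1-\lambda}$. The proof needs only the connectivity of the unconditioned pairs. This holds because the $1$-skeleton is connected and contains a triangle.
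\end{proof}

\subsection{Any number of variables}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The hypotheses survive two operations.

\emph{Conditioning} on $X_k$ deletes the last row and column of $C$.

\emph{Forgetting} $X_k$ replaces $C$ by the matrix $C'$ with entries
\[
c'_{ij}=\frac{c_{ij}+c_{ik}c_{jk}}{\sqrt{(1-c_{ik}^2)(1-c_{jk}^2)}}\qquad(i\ne j).
\]
This is Lemma~\ref{lem:three} for $(X_i,X_j,X_k)$, given each value of the remaining variables. The matrix $I-C'$ is the Schur complement of the last entry of $I-C$, rescaled to have unit diagonal. It is positive definite and $C'$ is entrywise nonnegative, so $\|C'\|<1$.

These are also the operations that conditioning and marginalization perform on a Gaussian precision matrix. By induction, for every $S$ and each value of $X_S$,
\begin{equation}\label{eq:allpairs}
(X_i,X_j)\text{ is }R_{ij\mid S}\text{-hypercontractive},
\end{equation}
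where $R_{ij\mid S}$ is the Gaussian partial correlation given $S$. The case $S=\emptyset$ is (a).

\medskip
We prove (b) by induction on $k$. Let $a'_i$ be the analogue of $a_i$ for $(X_1,\dots,X_{k-1})$. Then $(a_i')^2=D_{ik}-D_k$, so Lemma~\ref{lem:forms}(ii) gives
\[
a'_i\le a''_i:=\frac{a_i+c_{ik}a_k}{\sqrt{1-c_{ik}^2}} .
\]
The matrix $(I-C')^{-1}$ has nonnegative entries. Therefore
\[
F([k])=a_k^2+F([k-1])\le a_k^2+(a'')^{\top}(I-C')^{-1}a''=a^{\top}(I-C)^{-1}a ,
\]
where the last step is the block inversion formula.

\medskip
For (c), let $u_i=\sqrt{F(i)}$. We show by induction that
\begin{equation}\label{eq:witness}
w^{\top}R^{-1}w\le F([k])\quad\text{for some vector }w\text{ with }w_i\ge u_i\text{ for all }i .
\end{equation}
The induction is on set functions $F$ that satisfy the pair inequalities supplied by \eqref{eq:allpairs}. This class is closed under passing to $F(\cdot\mid k)$, and the case $k=1$ is trivial.

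Relabel so that $u_k$ is the largest of the $u_i$. Put $u_i'=\sqrt{F(i\mid k)}$ and $\theta_i=\arccos R_{ik}$. We claim that
\begin{equation}\label{eq:ui}
u_i\le u_k\cos\theta_i+u_i'\sin\theta_i .
\end{equation}
The plane vector $(u_k,u_i')$ has length $\sqrt{F(ik)}$. Let $\psi$ be its angle with the first axis. If $\psi\le\theta_i$, then Lemma~\ref{lem:forms}(iii) gives $u_i\le\sqrt{F(ik)}\cos(\theta_i-\psi)$, which is \eqref{eq:ui}. If $\psi>\theta_i$, then $u_i'\ge u_k\tan\theta_i$, so the right side of \eqref{eq:ui} is at least $u_k\ge u_i$.

Let $R'$ be the matrix of partial correlations given $k$. By induction there is $w'\ge u'$ with $(w')^{\top}(R')^{-1}w'\le F([k])-u_k^2$. Set $w_k=u_k$ and $w_i=u_k\cos\theta_i+w_i'\sin\theta_i$. Then $w\ge u$ by \eqref{eq:ui}, and block inversion gives $w^{\top}R^{-1}w=u_k^2+(w')^{\top}(R')^{-1}w'$. This proves \eqref{eq:witness}.

It follows that $\sum_iF(i)\le|w|^2\le\|R\|F([k])$. The diagonal entries of $(I-C)^{-1}$ are at least $1$, so $\|R\|\le(1-\|C\|)^{-1}$.
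\end{proof}

\section{Entropy decay for commuting Hamiltonians}\label{sec:quantum}

\subsection{The setting}

For $U\subseteq\Lambda$, let $M_U$ be the algebra of operators on $U$. Let $H_U$ be the sum of the terms of $H$ that meet $U$, and let $U^+$ be the union of $U$ with their supports. For $U$ of bounded diameter, the triple $(U,U^+,H_U)$ takes finitely many values up to translation, uniformly in $\Lambda$. By continuity we may assume that states have full rank.

Fix a Hermitian basis of the operators on one site. For a basis element $S$ at site $j$, write $e^{itH}Se^{-itH}=\sum_\xi e^{-i\xi t}S(\xi)$. Fix rates $\gamma(\xi)>0$ with $\gamma(-\xi)=e^{-\beta\xi}\gamma(\xi)$. The Davies generator at $j$ is
\[
\cL_j\rho=\sum_{S,\xi}\gamma(\xi)\Bigl(S(\xi)\rho S(\xi)^*-\tfrac12\{S(\xi)^*S(\xi),\rho\}\Bigr).
\]

Let $\cA_U$ be the algebra generated by $e^{itH}M_Ue^{-itH}$ for $t\in\mathbb R$. Because the terms commute, $H-H_U$ commutes with $\cA_U$, and $M_U\subseteq\cA_U\subseteq M_{U^+}$. This algebra does not depend on $\beta$ and is invariant under time evolution. So the Hilbert space splits as $\bigoplus_m\mathcal H_m\otimes\mathcal K_m$, with
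\[
\cA_U=\bigoplus_m1\otimes B(\mathcal K_m),\qquad H=\bigoplus_m(H_m\otimes1+1\otimes G_m).
\]
The spectrum of each $G_m$ has diameter at most $2\|H_U\|$. Let $\tau_m=e^{-\beta G_m}/\tr e^{-\beta G_m}$, let $P_m$ be the projection on the $m$th summand, and define
\[
E_U\rho=\bigoplus_m\tr_{\mathcal K_m}(P_m\rho P_m)\otimes\tau_m .
\]
This is an idempotent channel that acts only on $U^+$ and fixes $\sigma$. For $j\in U$ we have $E_jE_U=E_UE_j=E_U$, and the range of $E_U$ is the intersection of the ranges of these $E_j$. It is standard that $\cL_j$ is GNS-symmetric and that $e^{t\cL_j}\to E_{\{j\}}$ \cite{KB16,BCR22}, so this notation agrees with the introduction.

We use two measures of the entropy stored in a region:
\[
\cD_U(\rho)=\KL\rho{E_U\rho}=\KL\rho\sigma-\KL{E_U\rho}\sigma,\qquad
D_T(\rho)=\KL\rho\sigma-\KL{\rho_{T^c}}{\sigma_{T^c}} .
\]
By data processing, $D_T$ is nonnegative and increasing in $T$. Let $T\subseteq U$ and $\omega=E_U\rho$. Both $\sigma$ and $\omega$ have the form $\bigoplus_m(\cdot)\otimes\tau_m$, and the sites of $T$ form a tensor factor of each $\mathcal K_m$. Hence $\log\omega-\log\omega_{T^c}=\log\sigma-\log\sigma_{T^c}$, and
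\begin{equation}\label{eq:rebase}
D_T(\rho)=\KL\rho\omega-\KL{\rho_{T^c}}{\omega_{T^c}}\le\cD_U(\rho).
\end{equation}

We need the following published facts. Let $\|Y\|_\omega^2=\int_0^\infty\tr[Y(\omega+r)^{-1}Y(\omega+r)^{-1}]\,dr$.

\begin{fact}[see \cite{GR22}]\label{fact:GR}
\leavevmode
\begin{enumerate}
\item[(i)] If $\omega\le c\,\omega'$, then $\|Y\|^2_{\omega'}\le c\|Y\|^2_\omega$. For every channel $\Phi$, $\|\Phi Y\|_{\Phi\omega}\le\|Y\|_\omega$.
\item[(ii)] $\KL\rho\omega=\int_0^1(1-t)\|\rho-\omega\|^2_{\omega+t(\rho-\omega)}\,dt$.
\item[(iii)] A GNS-symmetric generator $\cL_0$ on a matrix algebra, with limit $E_0$, has a constant $\alpha_0>0$ with the following property. For every state $\rho$ of the system and any ancilla, $\alpha_0\KL\rho{E_0\rho}\le-\tr[\cL_0\rho\,(\log\rho-\log E_0\rho)]$.
\end{enumerate}
\end{fact}

Assume $\beta\le1$ from now on. The pinching inequality gives $\rho\le B_U\,\omega$ for $\omega=E_U\rho$, where $B_U$ depends only on $b$, $|U^+|$ and $\|H_U\|$. So (i) and (ii) imply
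\begin{equation}\label{eq:compare}
\frac{\|\rho-\omega\|_\omega^2}{2B_U}\le\cD_U(\rho)\le\|\rho-\omega\|_\omega^2 .
\end{equation}

\subsection{Two local inequalities}

The first is a version of the approximate tensorization of \cite{GR22} that is uniform in $\beta$.

\begin{lemma}\label{lem:locfact}
If $U$ has diameter at most $\ell$, then $\cD_U\le K_\ell\sum_{j\in U}\cD_j$, where $K_\ell$ is independent of $\Lambda$ and of $\beta\le1$.
\end{lemma}
\begin{proof}
Let $\omega=E_U\rho$. The maps $E_U$ and $E_j$, for $j\in U$, are idempotent and fix $\omega$. By Fact~\ref{fact:GR}(i) they are contractions for $\|\cdot\|_\omega$, so they are orthogonal projections.

The map $\sum_{j\in U}(1-E_j)$ is a map on $M_{U^+}$, tensored with the identity. It depends continuously on $\beta\in[0,1]$. Its kernel is the range of $E_U$, which has constant dimension. So its nonzero eigenvalues are at least some $g_\ell>0$, and
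\[
g_\ell\|\rho-\omega\|_\omega^2\le\sum_{j\in U}\|\rho-E_j\rho\|^2_\omega .
\]
Both $\rho$ and $E_j\rho$ are at most $B_U\omega$. By Fact~\ref{fact:GR}(i) and (ii), $\|\rho-E_j\rho\|_\omega^2\le2B_U\cD_j$. Now apply \eqref{eq:compare}.
\end{proof}

The second takes the place of the link hypothesis \eqref{eq:local}.

\begin{lemma}\label{lem:subadd}
If $U=A\cup A'$ has diameter at most $\ell$, then $D_U\le D_A+D_{A'}+\eta_\ell(\beta)\,\cD_U$, where $\eta_\ell(\beta)\to0$ as $\beta\to0$, uniformly in $\Lambda$.
\end{lemma}
\begin{proof}
Let $\omega=E_U\rho$ and $Y=\rho-\omega$. Obtain $\omega^0$ from $\omega$ by replacing each $\tau_m$ with the maximally mixed state. Then $\omega^0$ commutes with $M_U$. With $\varepsilon=2\beta\|H_U\|$, we have $e^{-\varepsilon}\omega\le\omega^0\le e^{\varepsilon}\omega$. In particular $\rho^0=\omega^0+e^{-\varepsilon}Y$ is a state. For $T\subseteq U$, put
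\[
\phi(T)=\KL{\rho_{T^c}}{\omega_{T^c}},\qquad\phi^0(T)=\KL{\rho^0_{T^c}}{\omega^0_{T^c}} .
\]
By \eqref{eq:rebase}, $D_T=\phi(\emptyset)-\phi(T)$. On the other hand, $\omega^0$ is maximally mixed on $U$ and a product across $U$ and $U^c$. So
\[
\phi^0(\emptyset)-\phi^0(T)=|T|\log b-\mathrm S(\rho^0)+\mathrm S(\rho^0_{T^c}),
\]
where $\mathrm S$ is the von Neumann entropy. This expression is nonnegative, and it is submodular in $T$ by strong subadditivity. Hence it is subadditive. It remains to show that $|\phi(T)-\phi^0(T)|\le o(1)\,\cD_U$ as $\varepsilon\to0$.

Let $\rho_t=\omega+tY$, $\rho^0_t=\omega^0+te^{-\varepsilon}Y$ and $\zeta=e^\varepsilon-e^{-\varepsilon}$. The difference $\rho^0_t-e^{-\varepsilon}\rho_t=\omega^0-e^{-\varepsilon}\omega$ lies between $0$ and $\zeta\omega$. Also $\rho_t\ge(1-t)\omega$. Therefore
\[
e^{-\varepsilon}\rho_t\le\rho_t^0\le\Bigl(1+\frac\zeta{1-t}\Bigr)\rho_t .
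\]
All these operator inequalities survive the partial trace over $T$. By Fact~\ref{fact:GR}(i) and (ii), we get $\phi^0(T)\le\phi(T)$ and
\[
e^{2\varepsilon}\phi^0(T)\ge\phi(T)-\|Y\|_\omega^2\int_0^1\frac{\zeta\,dt}{1-t+\zeta}=\phi(T)-\zeta\log(1+1/\zeta)\,\|Y\|_\omega^2 .
\]
Since $\phi(T)\le\cD_U$ and $\|Y\|_\omega^2\le2B_U\cD_U$, the lemma follows.
\end{proof}

\subsection{The global inequality}

We average over translates of a large box so that its interior outweighs its boundary, as in the Dobrushin--Shlosman criterion for classical systems \cite{DS85}.

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Let $r$ be the range of the interaction in the $\ell_\infty$ metric. Let $Q$ be a cube of side $L>2r$, and let $A_x=(x+Q)\cap\Lambda$ for $x\in\mathbb Z^d$. Define
\[
\Psi(\rho)=\sum_xD_{A_x}(\rho),\qquad\Sigma(\rho)=\sum_{j\in\Lambda}\cD_j(\rho).
\]
Fix $j\in\Lambda$. We bound the effect of $E_j$ on $D_A$, for $A=A_x$, in three cases.

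\emph{Interior.} Suppose the ball of radius $r$ about $j$ lies in $x+Q$. This happens for $(L-2r)^d$ values of $x$. Then $j^+\subseteq A$, so $E_j$ does not change $\rho_{A^c}$. Hence $D_A(E_j\rho)=D_A(\rho)-\cD_j(\rho)$.

\emph{Exterior.} Suppose $j$ is at distance more than $2r$ from $x+Q$, so that $j^+\cap A^+=\emptyset$. By commutativity,
\[
D_A(\rho)=-\mathrm S(A\mid A^c)_\rho+\tr\bigl[\rho\,(\beta H_A+\log\tr_Ae^{-\beta H_A})\bigr].
\]
The second term depends only on $\rho_{A^+}$, which $E_j$ preserves. A channel on $A^c$ cannot decrease the conditional entropy. Hence $D_A(E_j\rho)\le D_A(\rho)$.

\emph{Boundary.} The remaining values of $x$ number at most $n_L=(L+4r)^d-(L-2r)^d$. For these we argue as in \eqref{eq:key}. With $U=A\cup j^+$, Lemma~\ref{lem:subadd} and \eqref{eq:rebase} give
\[
D_A(E_j\rho)\le D_U(E_j\rho)\le D_U(\rho)\le D_A(\rho)+\cD_{j^+}(\rho)+\eta_{L+3r}(\beta)\,\cD_U(\rho).
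\]

Sum over $x$ and $j$, and apply Lemma~\ref{lem:locfact} to $\cD_{j^+}$ and $\cD_U$. This gives
\[
\sum_{j\in\Lambda}\bigl(\Psi(E_j\rho)-\Psi(\rho)\bigr)\le\Bigl(-(L-2r)^d+K'n_L+K'_L\,\eta_{L+3r}(\beta)\Bigr)\Sigma(\rho).
\]
Neither $K'$ nor $K'_L$ depends on $\Lambda$ or $\beta$, and $K'$ does not depend on $L$. Since $n_L=O(L^{d-1})$, we can choose $L$, and then $\beta_0$, so that the factor in parentheses is at most $-1$ for all $\beta\le\beta_0$.

Now start from $\rho_0=\rho$, and let $\rho_{t+1}=E_j\rho_t$ for a uniformly random $j$. In conditional expectation, one step lowers $\KL{\rho_t}\sigma$ by exactly $\Sigma(\rho_t)/|\Lambda|$, and it lowers $\Psi(\rho_t)$ by at least as much. Since $\Psi\ge0$, we have $\E\,\Sigma(\rho_t)\to0$. Lemma~\ref{lem:locfact} with $U=\Lambda$ then shows that $\E\KL{\rho_t}\sigma\to0$. Summing over the steps, and using \eqref{eq:rebase} and Lemma~\ref{lem:locfact} once more,
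\[
\KL\rho\sigma\le\Psi(\rho)\le\sum_x\cD_{A_x}(\rho)\le K\,\Sigma(\rho).
\]

Finally, $\log E_j\rho-\log\sigma$ commutes with $\cA_j$, so it pairs to zero with $\cL_j\rho$. Up to translation there are finitely many maps $\cL_j$. So Fact~\ref{fact:GR}(iii) gives $\alpha_0>0$, independent of $\Lambda$, such that
\[
-\frac{d}{dt}\Big|_{t=0}\KL{e^{t\cL}\rho}\sigma=-\sum_j\tr\bigl[\cL_j\rho\,(\log\rho-\log E_j\rho)\bigr]\ge\alpha_0\Sigma(\rho)\ge\frac{\alpha_0}K\KL\rho\sigma .
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Tightness and the degree of expanders}\label{sec:tight}

Section~\ref{sec:sharp} uses finiteness only through Lemma~\ref{lem:apriori}. So Theorem~\ref{thm:sharp} also holds for real-valued variables, whenever each conditioned pair is $c$-hypercontractive for some $c<1$.

Take $\pi=N(0,\Gamma)$ with $\Gamma=(I-C)^{-1}$. By Nelson's theorem, a Gaussian pair with correlation $c\ge0$ is $c$-hypercontractive, and this constant is optimal. So the hypotheses hold and (a) is an equality. For $\nu=N(m,\Gamma)$,
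\[
F([k])=\tfrac12m^{\top}(I-C)m,\qquad D_i=\tfrac12\bigl((I-C)m\bigr)_i^2,\qquad F(i)=\frac{m_i^2}{2\Gamma_{ii}} .
\]
Both inequalities in (b) are equalities when $m$ is the Perron vector of $C$. The first inequality in (c) is an equality when $(m_i/\sqrt{\Gamma_{ii}})_i$ is a top eigenvector of $R$. For $k=3$ with equal correlations $\tau$, the conditional correlations are $\frac\tau{1+\tau}$. This is the relation between links and $1$-skeleton found on the sphere in \cite{LMSY23}.

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
A $\mu$-hypercontractive graph is $\mu$-entropic, by taking $t=1$ in the definition. So in both cases the $1$-skeleton is $\mu$-entropic with $\frac{1-\mu}{1+\mu}=\kappa$. That is,
\begin{equation}\label{eq:kappa}
(1+\kappa)F_1(\nu)\le F_2(\nu)\quad\text{for every distribution }\nu\text{ on edges}.
\end{equation}

For (a), let $\Delta$ be the maximum number of neighbors. There are at most $N\Delta/2$ edges, so some edge has weight at least $2/(N\Delta)$. Take $\nu$ to be the point mass at this edge. Then \eqref{eq:kappa} gives $(1+\kappa)\log(N/2)\le\log(N\Delta/2)$.

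For (b), take $\nu$ uniform on the edges of one vertex link. Then $F_1=\log\frac1p$ and $F_2=\log\frac1{pp'}$, so $p'\le p^{\kappa}$. If $npp'\ge1$, then $np^{1+\kappa}\ge1$, which is the same as $(np)^{1+\kappa}\ge n^\kappa$.
\end{proof}

\end{document}
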